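\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{microtype}
\usepackage{hyperref}

\def\bC{\mathbb{C}}
\def\bQ{\mathbb{Q}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\barM{\overline{\cM}}
\def\ct{\cM^{\mathrm{ct}}}
\def\eps{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Almost all algebraic cycles are non-tautological]{Almost all algebraic cycles on moduli spaces of curves of compact type are non-tautological}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, as $g\to\infty$ with $n=O(g)$, tautological classes make up an exponentially small fraction of the algebraic cohomology of $\ct_{g,n}$. This holds for the total dimension, and also in each individual codimension away from the two ends of the tautological ring. The first statement remains true after any finite set of algebraic classes is added to the tautological ones. The cycles responsible are glued together from bielliptic loci. The main new ingredient is a convergence theorem for the Hilbert series of the tautological rings, which allows us to compare growth rates without knowing the tautological relations.
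\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\subsection{Tautological classes on curves of compact type}

Let $\ct_{g,n}\subset\barM_{g,n}$ be the moduli space of stable curves of compact type, that is, of those whose dual graph is a tree. Its rational cohomology has two distinguished subrings
\begin{equation*}
RH^{*}(\ct_{g,n})\subset AH^{*}(\ct_{g,n}),
\end{equation*}
which we grade by codimension. The larger one is spanned by the classes of all algebraic cycles. The smaller one is the \textit{tautological ring}, spanned by boundary strata decorated with monomials in $\kappa$ and $\psi$ classes \cite[Appendix A]{gp}.

Nearly all explicit intersection theory on moduli spaces of curves takes place in the tautological ring, so one would like to know how much of the algebraic cohomology it accounts for. The obvious difficulty is that neither ring has been computed. The tautological ring of $\ct_{g,n}$ ends in codimension $2g-3+n$, but its relations are not known in general, and it need not be Gorenstein; see \cite{cls}.

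\subsection{Known non-tautological cycles}

The first algebraic classes outside the tautological ring were loci of double covers, found by Graber-Pandharipande \cite{gp}. Their method has since been extended to bielliptic loci of higher genus by van Zelm \cite{vanzelm}, to covers of higher degree by Lian \cite{lian}, and to the open moduli spaces $\cM_{g,n}$ for infinitely many $(g,n)$ in \cite{arena,ft}. We will use the following case.

\begin{thm}[{\cite[Theorem 2]{vanzelm}, \cite[Theorem B]{arena}}]\label{bielliptic}
Let $h=12$, or let $h\ge16$ be even. Then, the class in $H^{2h-2}(\cM_h)$ of the locus of bielliptic curves is non-tautological.
\end{thm}

These results concern particular cycles, and do not indicate whether such cycles are rare or typical. It is known that the full cohomology of $\cM_g$ is far larger than its tautological ring \cite{hz,cgp}, but the arguments for this produce no algebraic classes. In the opposite direction, Choi-Kiem \cite[\S7]{ck} show that for fixed $g\ge2$ and $n\to\infty$, the proportion of the even cohomology of $\barM_{g,n}$ that is tautological tends to $1$.

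\subsection{New results}

We show that on curves of compact type of large genus, it is the tautological classes that are rare.

\begin{thm}\label{main_thm}
For every $\eps>0$, there exist $\theta<1$ and $g_0$ such that the following hold whenever $g\ge g_0$ and $0\le n\le g/\eps$.
\begin{enumerate}[(i)]
\item We have
\begin{equation*}
\dim RH^{*}(\ct_{g,n})\le\theta^g\dim AH^{*}(\ct_{g,n}).
\end{equation*}
\item For every $k$ with $\eps g\le k\le(2-\eps)g+n$, we have
\begin{equation*}
\dim RH^{k}(\ct_{g,n})\le\theta^g\dim AH^{k}(\ct_{g,n}).
\end{equation*}
\end{enumerate}
\end{thm}

In particular, $AH^{*}(\ct_g)$ needs exponentially many generators as a module over the tautological ring. Every cycle used in the proof is obtained by gluing tautological classes to pullbacks of the bielliptic locus in genus 12. Thus, Hurwitz cycles and boundary maps already account for an exponential gap.

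A natural response to the existence of non-tautological classes is to add some of them to the list of generators. Our second result says that adding finitely many does not help. Let $\cF$ be a finite set of homogeneous algebraic classes, each on some $\ct_{g,n}$. Let
\begin{equation*}
R_{\cF}^{*}(\ct_{g,n})\subset AH^{*}(\ct_{g,n})
\end{equation*}
be the smallest system of subspaces which contains $\cF$ and the fundamental classes, and is preserved by relabeling the marked points, pushforward along gluing maps, pullback along forgetful maps, and multiplication by $\kappa$ and $\psi$ classes. For $\cF=\emptyset$, this is the system of tautological rings.

\begin{thm}\label{enlargement_thm}
For every finite set $\cF$ and every $\eps>0$, there exist $\theta<1$ and $g_0$ such that
\begin{equation*}
\dim R_{\cF}^{*}(\ct_{g,n})\le\theta^g\dim AH^{*}(\ct_{g,n})
\end{equation*}
whenever $g\ge g_0$ and $0\le n\le g/\eps$.
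\end{thm}

Our methods have the following limits. They rely on dual graphs being trees, and we obtain no analogous statement for $\barM_g$ or $\cM_g$. In particular, we do not answer the question raised in \cite{gp} of whether $\cM_g$ has non-tautological classes of codimension less than $g-1$. The systems $R_{\cF}^{*}$ are a linear analogue of the semi-tautological extensions of \cite{clp}: we do not close them under arbitrary products or K\"unneth components. Finally, we give no numerical value for $\theta$.

\subsection{Summary of proof}

There are three steps. To describe them, we take $n=0$ and $\cF=\emptyset$, and ignore the grading. Put
\begin{equation*}
U(x)=\sum_{g\ge1}\dim RH^{*}(\ct_{g,2})\,x^g,
\end{equation*}
and let $\rho$ be its radius of convergence.

\begin{itemize}
\item \underline{Step 1 (\S\ref{chains}):} We consider chains of curves which alternately carry an arbitrary tautological class and the bielliptic class in genus $h$. By intersecting with boundary strata, we show that the resulting classes satisfy only the relations that already hold in the separate tautological factors. Thus, $\dim AH^{*}(\ct_g)$ grows at least as fast as the coefficients of $(1-x^hU(x))^{-1}$.

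\item \underline{Step 2 (\S\ref{convergence}):} Step 1 gives no exponential gain if $\rho^hU(\rho)\le1$. We exclude this by proving that $U(\rho)=\infty$. The idea is to cut each decorated tree at a central vertex. If $U(\rho)$ were finite, this would give a quadratic inequality for the tail of $U$, forcing convergence beyond $\rho$.

\item \underline{Step 3 (\S\ref{comparison}):} It follows that $x^hU(x)=1$ for some $x<\rho$, so the algebraic classes have the larger growth rate. Two further variables, which record the marked points and the codimension, give the full statements.
\end{itemize}

The use of self-intersection in Step 1 to detect a class pushed forward from the boundary comes from \cite[Theorem 4]{gp}. Step 2 is in the spirit of the pattern theorems of Kesten \cite{kesten} and Madras \cite{madras}. That a new free generator increases the growth rate is a familiar phenomenon for graded algebras, cf. \cite{piontkovski}, and the choice of parameters in Step 3 is the exponential tilting of large deviation theory.

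\subsection{Conventions}

The ground field is $\bC$, moduli spaces are stacks, and cohomology has rational coefficients. We use the K\"unneth isomorphism without comment. The symbol $\kappa$ refers to the classes $\kappa_i$ with $i\ge1$. Sums of non-negative terms may take the value $\infty$, and $0^0=1$.

\section{Preliminaries}\label{prelim}

\subsection{Boundary strata}

For a stable tree $A$ of genus $g$ with $n$ legs, write $\ct_A=\prod_v\ct_v$ for the product of the moduli spaces attached to its vertices, and $\xi_A:\ct_A\to\ct_{g,n}$ for the gluing map. Gluing maps and forgetful maps are proper on compact type spaces, being base changes of the corresponding maps of spaces of stable curves. They therefore induce pushforwards in cohomology.

Let $A,B$ be two such trees. A \textit{generic $(A,B)$-tree} is a stable tree $\Gamma$ with contractions onto $A$ and onto $B$, such that no edge is contracted by both. Let $\xi_{\Gamma,A}:\ct_\Gamma\to\ct_A$ and $\xi_{\Gamma,B}:\ct_\Gamma\to\ct_B$ be the induced maps. The fiber product of $\xi_A$ and $\xi_B$ and its excess bundle are computed in \cite[Appendix A]{gp}. For any algebraic class $y$ on $\ct_B$, the excess intersection formula then gives
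\begin{equation}\label{excess}
\xi_A^{*}\xi_{B*}y=\sum_{\Gamma}(\xi_{\Gamma,A})_{*}\Big(\xi_{\Gamma,B}^{*}y\cdot\prod_{(\ell,\ell')}(-\psi_\ell-\psi_{\ell'})\Big).
\end{equation}
The sum is over isomorphism classes of generic $(A,B)$-trees, and the product is over the edges $(\ell,\ell')$ of $\Gamma$ that survive in both $A$ and $B$.

\subsection{Tautological classes}

We need only two standard facts about the size of the tautological ring.

\begin{lem}\label{range}
We have $RH^k(\ct_{g,n})=0$ for $k>2g-3+n$. If $n\ge1$ and $0\le k\le2g-3+n$, then $\psi_1^k\neq0$ in $RH^k(\ct_{g,n})$.
\end{lem}

\begin{proof}
The vanishing is proved in \cite{gv}. By \cite[Corollaire 8.2.8]{deligne}, a class on $\barM_{g,n}$ that restricts to zero on $\ct_{g,n}$ is pushed forward from $\barM_{g-1,n+2}$, and is hence annihilated by $\lambda_g$. On the other hand, $\int_{\barM_{g,n}}\lambda_g\psi_1^{2g-3+n}\neq0$ by \cite{fp}.
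\end{proof}

For $t>0$, put $\zeta(t)=\log t/(t-1)$, with $\zeta(1)=1$.

\begin{lem}\label{genus_zero}
If $t>0$ and $z>\zeta(t)$, then
\begin{equation*}
\sum_{n\ge1}\sum_{k\ge0}\dim RH^k(\ct_{0,n+2})\,t^k\frac{z^n}{n!}=\infty.
\end{equation*}
\end{lem}

\begin{proof}
All cohomology of $\ct_{0,n+2}=\barM_{0,n+2}$ is tautological \cite{keel}. This space has a birational morphism onto the smooth projective Losev-Manin space $\overline{L}_n$, so its Betti numbers are at least those of $\overline{L}_n$. The latter are the Eulerian numbers, with generating function
\begin{equation*}
1+\sum_{n\ge1}\sum_{k\ge0}\dim H^{2k}(\overline{L}_n)\,t^k\frac{z^n}{n!}=\frac{t-1}{t-e^{(t-1)z}},
\end{equation*}
read as $1/(1-z)$ when $t=1$; see \cite{lm}. This function has a pole at $z=\zeta(t)$.
\end{proof}

\subsection{Finite enlargements}

From now on, $\cF$ is fixed (and possibly empty), and we abbreviate
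\begin{equation*}
S^k(g,n)=R^k_{\cF}(\ct_{g,n}),\qquad S(g,n)=\bigoplus_kS^k(g,n).
\end{equation*}
For a vertex $v$ of a stable tree, $S(v)\subset H^{*}(\ct_v)$ denotes the corresponding space.

\begin{defn}
A \textit{decoration} of a vertex $v$ is a monomial in the $\kappa$ and $\psi$ classes on $\ct_v$, multiplied either by $1$ or by the pullback of one element of $\cF$ along a map forgetting some of the markings and relabeling the others. A \textit{decorated tree} is a stable tree $A$ with a decoration at each vertex. Its class is the pushforward by $\xi_A$ of the product of the decorations.
\end{defn}

\begin{lem}\label{spanning}
The space $S(g,n)$ is spanned by the classes of decorated trees. Moreover, $\dim S^k(g,n)\le\dim S^k(g,n+1)$.
\end{lem}

\begin{proof}
The span of the decorated trees lies in $S$, contains $\cF$ and the fundamental classes, and is preserved by relabeling, gluing, and multiplication by $\kappa$ and $\psi$. Let $\pi$ forget one point, and let $\sigma_i$ be its sections. The pullback by $\pi$ of a monomial in $\kappa,\psi$ is a polynomial in $\kappa,\psi$, plus pushforwards of such polynomials by the $\sigma_i$. Because $\sigma_i^{*}\pi^{*}$ is the identity, the pullback of any decoration is a combination of decorated trees. Applying this at each vertex shows that the span is preserved by $\pi^{*}$, which proves the first claim.

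The second follows from the formula $\pi_{*}(\psi_{n+1}\cdot\pi^{*}y)=(2g-2+n)y$.
\end{proof}

\section{Intersections of bielliptic chains with boundary strata}\label{chains}

Fix a genus $h$ as in Theorem \ref{bielliptic} which is larger than the genus of every element of $\cF$. When $\cF=\emptyset$, we take $h=12$. Let $\pi:\ct_{h,2}\to\ct_h$ forget both points, and let $\beta\in AH^{h-1}(\ct_{h,2})$ be the pullback by $\pi$ of the class of the closure of the bielliptic locus.

\subsection{A functional detecting the bielliptic class}

By Theorem \ref{bielliptic}, there is a linear form $\tau_0$ on $H^{*}(\cM_h)$ which is non-zero on the bielliptic class, zero on tautological classes, and zero in all degrees other than $2h-2$. Define
\begin{equation*}
\tau:H^{*}(\ct_{h,2})\to\bQ,\qquad\tau(y)=\tau_0\big((\pi_{*}y)|_{\cM_h}\big).
\end{equation*}
As $\pi_{*}(\psi_1\psi_2)=(2h-1)(2h-2)$, we may scale $\tau_0$ so that
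\begin{equation}\label{tau_values}
\tau(\psi_1\psi_2\beta)=1,\qquad\tau(\psi_1\beta)=\tau(\psi_2\beta)=\tau(\beta)=0.
\end{equation}

Call a class on $\ct_{h,m}$ \textit{negligible} if it is a sum of a tautological class and of pushforwards of arbitrary classes from strata having no vertex of genus $h$. Negligible classes are preserved by multiplication by $\psi$ classes and by gluing on a 3-pointed rational curve. The functional $\tau$ vanishes on the negligible classes of $\ct_{h,2}$.

\begin{lem}\label{negligible}
Let $y\in S(g,n)$, and let $A$ be a stable tree of genus $g$ with $n$ legs, having a vertex $u$ of genus $h$. Then, $\xi_A^{*}y$ is a sum of pure tensors whose factor at $u$ is negligible.
\end{lem}

\begin{proof}
We may assume that $y$ is the class of a decorated tree $B$. Consider the term of \eqref{excess} indexed by $\Gamma$. If no vertex of $\Gamma$ over $u$ has genus $h$, the claim holds by definition.

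Otherwise, one vertex $u'$ over $u$ has genus $h$, and the rest have genus 0. The image of $u'$ in $B$ has genus at least $h$, so its decoration involves no element of $\cF$. Hence, the K\"unneth factors at $u'$ are tautological. So are those at the rational vertices, by \cite{keel}. The factors at $u$ of this term are therefore tautological.
\end{proof}

\subsection{Linear independence of chains}

\begin{defn}\label{chain_def}
A \textit{chain} of length $r\ge1$ is a stable tree which is a path with vertices
\begin{equation*}
w_0,\ v_1,\ w_1,\ v_2,\ \ldots,\ v_r,\ w_r,
\end{equation*}
in this order, such that:
\begin{itemize}
\item each $v_i$ has genus $h$ and no legs,
\item $w_0$ has genus 1 and no legs, and
\item $w_r$ has genus at least 2.
\end{itemize}
We call the $v_i$ \textit{black} and the $w_i$ \textit{white}.
\end{defn}

The last two conditions serve only to distinguish the ends of the path. For a chain $A$ of genus $g$ with $n$ legs, define
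\begin{equation*}
\Phi_A:\bigotimes_{i=0}^{r}S(w_i)\to AH^{*}(\ct_{g,n}),\qquad\Phi_A(y)=\xi_{A*}(y\otimes\beta^{\otimes r}),
\end{equation*}
where one copy of $\beta$ is placed at each black vertex.

\begin{prop}\label{independence}
The map $\bigoplus_A\Phi_A$, where $A$ ranges over the chains of genus $g$ with $n$ legs, is injective.
\end{prop}

\begin{proof}
For a chain $A$ of length $r$, let
\begin{equation*}
D_A:H^{*}(\ct_{g,n})\to\bigotimes_{i=0}^rH^{*}(\ct_{w_i})
\end{equation*}
be the map given by pulling back by $\xi_A$ and applying $\tau$ at every black vertex. Let $B$ be a chain of length at most $r$. We claim that $D_A\Phi_B=0$ if $B\neq A$, and that $D_A\Phi_A(y)=y$. The proposition follows: given a relation, apply $D_A$ for a longest chain $A$ that appears in it.

Compute $D_A\Phi_B(y)$ using \eqref{excess}, and suppose that $\Gamma$ makes a non-zero contribution. Let $v$ be a black vertex of $A$, and let $\Gamma_v$ be the subtree of $\Gamma$ lying over $v$. As $\tau$ kills negligible classes, $\Gamma_v$ has a vertex $u$ of genus $h$. By stability, there are only two possibilities:
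\begin{enumerate}[(a)]
\item $u$ has valence 2, and is the only vertex of $\Gamma_v$, or
\item $u$ has valence 1, and is joined inside $\Gamma_v$ to a trivalent rational vertex.
\end{enumerate}

Let $v'$ be the image of $u$ in $B$. If $v'$ were white, then Lemma \ref{negligible} would apply to the class at $v'$. The factor at $v$ of the term indexed by $\Gamma$ would then be negligible, and the contribution would vanish. Thus, $v'$ is black, and the same two possibilities describe the subtree $\Gamma_{v'}$ over $v'$. If $u$ had valence 1, its edge would lie in both $\Gamma_v$ and $\Gamma_{v'}$, contradicting genericity. Therefore, $\Gamma_v=\Gamma_{v'}=\{u\}$, and both edges at $u$ survive in $A$ and in $B$.

It follows that $v\mapsto v'$ is an injection from the black vertices of $A$ to those of $B$. By the assumption on lengths, it is a bijection. Every edge of a chain meets a black vertex, so $A$ and $B$ retain the same edges of $\Gamma$, and by genericity $A\cong\Gamma\cong B$. This isomorphism cannot reverse the path, so $A=B$ and both contractions are the identity.

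The one remaining term is $y\otimes\beta^{\otimes r}$, multiplied by $-\psi_\ell-\psi_{\ell'}$ for each of the $2r$ edges. By \eqref{tau_values}, the only monomial to survive $\tau$ is the one in which every $\psi$ class lies on a black vertex, and it contributes $y$.
\end{proof}

\section{Convergence of the two-pointed series}\label{convergence}

\subsection{Weights}

We treat two settings at once.
\begin{itemize}
\item \underline{Graded case:} $\cF=\emptyset$, and $P$ is the set of triples $p=(x,z,t)$ with $x,z\ge0$ and $t>0$.
\item \underline{Ungraded case:} $\cF$ is arbitrary, and $P$ is the set of such triples with $t=1$.
\end{itemize}
In both cases, we put $\bar t=\max(1,t)$ and $P_0=\{p\in P:x\bar t^{\,2}<1\}$.

For $j=1,2$, choose a homogeneous basis of each space $S(g,n+j)$ with $n\ge0$ and $2g-2+n+j>0$, and let $\cB_j$ be the disjoint union of these bases. We call the first $n$ markings \textit{labels} and the last $j$ \textit{free}. An object of genus $g$ and codimension $k$ with $n$ labels has \textit{size} $2g+n$, and its \textit{weight} at $p$ is
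\begin{equation*}
w=x^g\,t^{k+1}\,\frac{z^n}{n!}.
\end{equation*}
Any finite set of positive integers may serve as the set of labels of a basis element, by means of the order-preserving bijection with $\{1,\ldots,n\}$. Weights are multiplicative, in the following sense. If two objects are glued along free markings, and the labels are distributed between them in all possible ways, then the total weight of the results is the product of the two weights.

Define
\begin{equation*}
T(p)=\sum_{b\in\cB_1}w(b),\qquad U(p)=\sum_{b\in\cB_2}w(b)=\sum_{g,n,k}\dim S^k(g,n+2)\,x^gt^{k+1}\frac{z^n}{n!}.
\end{equation*}
Let $T_N,U_N$ be the polynomials obtained by keeping the terms of size at most $N$. By Lemma \ref{spanning}, each coefficient of $T$ is at most the corresponding coefficient of $U$.

\begin{lem}\label{bounds}
If $U(p)<\infty$, then $x\bar t^{\,2}<1$ and $z\le\zeta(t)$.
\end{lem}

\begin{proof}
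By Lemma \ref{range}, the monomials $x^gt$ and $x^gt^{2g}$ appear in $U$ for every $g\ge1$. This gives the first inequality. The second is Lemma \ref{genus_zero}.
\end{proof}

The goal of this section is the following.

\begin{prop}\label{open}
The set $\{p\in P:U(p)<\infty\}$ is open in $P$.
\end{prop}

\subsection{Stars}

We first bound the contribution of a single vertex, whose genus and valence may both be arbitrarily large.

\begin{defn}
A \textit{$j$-star} is a decorated stable vertex $v$ with $j$ ordered free half-edges, each of whose other half-edges either carries a label or is glued to an element of $\cB_1$, called a \textit{branch}. The labels on $v$ and on the branches together form a set $\{1,\ldots,n\}$. Stars are taken up to permutation of the non-free half-edges.

If $v$ has genus $g_v$ and valence $m$, we require the decoration to have degree at most $3g_v-3+m$, and in the graded case at most $2g_v-3+m$.
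\end{defn}

The decorations excluded by the last requirement are zero, by dimension or by Lemma \ref{range}. A $j$-star defines a class in some $S^k(g,n+j)$, and we give it the corresponding size and weight, whether or not that class vanishes.

\begin{lem}\label{stars}
Let $Q\subset P_0$ be compact. There is a constant $K$ such that, for all $p\in Q$, $j\le4$, and $N\ge0$, the $j$-stars whose branches all have size at most $N$ have total weight at most $K\exp(KT_N(p))$.
\end{lem}

\begin{proof}
Choose $0<s<1$ such that $x\bar t^{\,2}\le s^4$ on $Q$. Consider a star whose vertex has genus $g_v$ and valence $m$, and let $d$ be the degree of its monomial in $\kappa,\psi$. We use three estimates.
\begin{itemize}
\item The decoration contributes a factor of at most $\bar t^{\,2g_v+m}$ to the weight.
\item We have $1\le s^{d-3g_v-m}$.
\item The number of choices for the factor coming from $\cF$ is bounded by a polynomial in $m$, hence by $K_0s^{-m}$ for some constant $K_0$.
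\end{itemize}
After these estimates, a half-edge carrying $\psi^a$ contributes $\bar t\,s^{a-2}$. Put $c=\bar t\,s^{-2}/(1-s)$, the sum of these contributions over $a\ge0$.

The half-edges leading to at least one label are distinguished from one another by their labels, so they are counted by the exponential formula. The remaining non-free half-edges form a multiset of pairs $(a,b)$, where $b\in\cB_1$ has no labels. The total weight is therefore at most
\begin{equation*}
K_0\,t\,c^j\sum_{g_v\ge0}\Big(\frac{x\bar t^{\,2}}{s^{3}}\Big)^{g_v}\cdot\prod_{i\ge1}\frac{1}{1-s^i}\cdot\exp\Big(cz+c\sum_{n(b)>0}w(b)\Big)\cdot\prod_{n(b)=0}\ \prod_{a\ge0}\frac{1}{1-\bar t\,s^{a-2}w(b)}.
\end{equation*}
Here, $b$ ranges over the elements of $\cB_1$ of size at most $N$, and $n(b)$ is the number of labels of $b$.

The factors preceding the exponential are bounded on $Q$. Suppose that $b$ has no labels, genus $g\ge1$, and codimension $k$. Either $t=1$, or $k\le2g-2$ by Lemma \ref{range}. In both cases, $\bar t\,w(b)\le(x\bar t^{\,2})^g\le s^4$. Each factor of the last product thus has the form $(1-y)^{-1}$ with $0\le y\le s^2$, and is at most $\exp(y/(1-s^2))$. The last product is then at most $\exp(cT_N(p)/(1-s^2))$, and the lemma follows.
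\end{proof}

\subsection{Cutting at a central vertex}

For $j=1,2$, a \textit{$j$-configuration} is a $j$-star to each of whose free half-edges we glue either nothing or an element of $\cB_2$, along its first free marking. The elements of $\cB_2$ used are also called branches. As before, a configuration has a size, a weight, and a class in some $S^k(g,n+j)$. It is \textit{balanced} if each branch has at most half the size of the whole.

\begin{lem}\label{cutting}
The space $S^k(g,n+1)$ is spanned by balanced 1-configurations. The space $S^k(g,n+2)$ is spanned by 2-configurations in which each branch from $\cB_2$ has at most half the size of the whole.
\end{lem}

\begin{proof}
Take a decorated tree with $j$ free legs. Give each vertex a size equal to twice its genus plus its number of labels; these add up to $2g+n$.

If $j=1$, choose a vertex $v$ such that every component of its complement has at most half the total size. Such a vertex exists in any tree with non-negative sizes on its vertices. If $j=2$, choose $v$ on the path between the free legs, such that the components of the complement containing a free leg have at most half the total size. To find it, assign the size of each subtree hanging off the path to its point of attachment, and walk along the path until the accumulated size first reaches half of the total.

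Each component of the complement of $v$ is a decorated tree, with either one or two free legs once we include its edge to $v$. We expand its class in the basis $\cB_1$ or $\cB_2$, and conclude by Lemma \ref{spanning}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{open}]
Suppose that $U(p_0)<\infty$, so that $p_0\in P_0$ by Lemma \ref{bounds}. For $u>1$, write $u\cdot p=(u^2x,uz,t)$. Replacing $p$ by $u\cdot p$ multiplies the weight of an object of size $N$ by $u^N$. Choose $u>1$ and a compact neighborhood $Q$ of $p_0$ in $P$ with $Q\cup u\cdot Q\subset P_0$. Let $K$ be the constant of Lemma \ref{stars} for $Q\cup u\cdot Q$, and put
\begin{equation*}
V=U(p_0)+2,\qquad C=9Ke^{KV}(1+V)^2.
\end{equation*}

We now make four choices, in order.
\begin{enumerate}[(1)]
\item Choose $\delta>0$ so small that $\eta=3(C+2)\delta$ satisfies $\eta\le1$ and $C\eta^2\le\delta$.

\item Choose $L\ge1$ such that $2(U(p_0)-U_L(p_0))<\delta$. Call a branch \textit{large} if its size exceeds $L$. For $N\ge L$, put
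\begin{equation*}
Y_N=T_N-T_L,\qquad Z_N=U_N-U_L,\qquad W_N=Y_N+Z_N.
\end{equation*}

\item Consider the objects obtained from a 1- or 2-configuration by removing at most one branch, and remembering where it was attached. Those having no large branch have total weight at $u\cdot p$ at most some constant $C_L$, uniformly for $p\in Q$. This follows from Lemma \ref{stars}, as $T_L$ and $U_L$ are polynomials. Choose $M\ge2L$ with $2C_Lu^{-M/2}\le\delta$.

\item Choose a neighborhood $Q'\subset Q$ of $p_0$ on which $U_L\le U(p_0)+1$ and $W_M\le\delta$. This is possible by (2) and the continuity of polynomials.
\end{enumerate}

Fix $p\in Q'$, and evaluate all weights at $p$. We prove by induction that $W_N\le\eta$ for all $N\ge M$, which implies that $U(p)<\infty$. The case $N=M$ holds by (4). Let $N>M$, and assume that $W_{N-1}\le\eta$. In particular, $T_{N-1}\le U_{N-1}\le V$. We divide the configurations of Lemma \ref{cutting} with size in the interval $(M,N]$ into three types, and bound the weight of each type for fixed $j$.

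\begin{itemize}
\item \underline{Balanced, with at least two large branches.} Remove two large branches. Each was attached either at a non-free half-edge of the star, which we now declare free, or at one of at most two free half-edges. This gives at most nine cases. In each, what remains is a star with at most four free half-edges, together with at most two branches from $\cB_2$, and all branches have size at most $N-1$. By Lemma \ref{stars}, the total weight is at most $CW_{N-1}^2$.

\item \underline{Balanced, with at most one large branch.} Remove the large branch, if there is one. What remains has no large branch, and has size greater than $M/2$. By (3), the total weight is at most $C_Lu^{-M/2}(1+W_{N-1})\le\delta$.

\item \underline{Not balanced.} This occurs only for $j=2$. One branch from $\cB_1$ has more than half of the total size. It is large and has size at most $N$, while all other branches have size at most $N-1$. Removing it and applying Lemma \ref{stars}, we find that the total weight is at most $CY_N$.
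\end{itemize}

The dimension of a vector space is at most the cardinality of a spanning set, so Lemma \ref{cutting} yields
\begin{align*}
Y_N&\le Y_M+\delta+CW_{N-1}^2,\\
Z_N&\le Z_M+\delta+CW_{N-1}^2+CY_N.
\end{align*}
By (1) and (4), the first line gives $Y_N\le3\delta$, and the second then gives $Z_N\le3\delta+3C\delta$. Hence, $W_N\le3(C+2)\delta=\eta$, completing the induction.
\end{proof}

\section{Comparison of growth rates}\label{comparison}

Fix a real number $\nu\ge0$. In the graded case, fix also $\alpha$ with $0<\alpha<2+\nu$; in the ungraded case, put $\alpha=0$. The numbers $\nu$ and $\alpha$ will be the limits of $n/g$ and, in the graded case, of $k/g$. Define
\begin{equation*}
\mu(p)=xz^{\nu}t^{\alpha},\qquad G_N(p)=x^ht^hU_N(p).
\end{equation*}

The polynomial $G_N$ counts the pieces from which chains are built. A \textit{block} is a black vertex carrying $\beta$, together with its two edges and the white vertex following it. If the white vertex carries an element of $\cB_2$ of genus $g$ and codimension $k$, the block contributes $g+h$ to the genus of the chain, and $k+h+1$ to its codimension. These are the exponents of $x$ and $t$ in the corresponding term of $G_N$.

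\subsection{Choice of parameters}

Let $P'\subset P$ be the subset on which $x>0$, and on which $z>0$ if $\nu>0$ and $z=0$ if $\nu=0$.

\begin{lem}\label{tilt}
There exist $N$ and $p\in P'$ such that $U(p)<\infty$, $G_N(p)=1$, and the following hold at $p$, the second only in the graded case:
\begin{equation*}
z\,\partial_zG_N=\nu\,x\,\partial_xG_N,\qquad t\,\partial_tG_N=\alpha\,x\,\partial_xG_N.
\end{equation*}
\end{lem}

\begin{proof}
We have $U(0,0,1)=0$, so $U$ is finite near $(0,0,1)$ by Proposition \ref{open}. Decreasing $x$ if necessary, we find a point $q\in P'$ at which $x^ht^hU\le1$. Put
\begin{equation*}
E=\{p\in P':U(p)<\infty,\ \mu(p)\ge\mu(q)\}.
\end{equation*}

We claim that $E$ is relatively compact in $P'$. By Lemma \ref{bounds}, every $p\in E$ satisfies
\begin{equation*}
0<\mu(q)\le\mu(p)\le\bar t^{\,-2}\zeta(t)^{\nu}t^{\alpha}.
\end{equation*}
In the graded case, the right-hand side tends to 0 as $t\to0$ and as $t\to\infty$, because $0<\alpha<2+\nu$. Thus, in both cases $t$ stays in a compact subset of $(0,\infty)$. Lemma \ref{bounds} then bounds $x$ and $z$ from above. Finally, the inequality $\mu(p)\ge\mu(q)$ bounds $x$ away from 0, and also $z$ if $\nu>0$. This proves the claim.

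Choose a compact set $\cK\subset P'$ whose interior in $P'$ contains $E$. For each $N$, let $p_N$ maximize $\mu$ on the compact set $\{p\in\cK:G_N(p)\le1\}$, which contains $q$. Let $p_\infty\in\cK$ be a limit point of the $p_N$. The polynomials $G_N$ increase with $N$, so $G_N(p_\infty)\le1$ for every $N$. It follows that $U(p_\infty)<\infty$, and so $p_\infty\in E$.

By Proposition \ref{open}, there is now an $N$ such that $p=p_N$ lies in the interior of $\cK$ and satisfies $U(p)<\infty$. As $\mu$ is strictly increasing in $x$, maximality forces $G_N(p)=1$. Then, $\partial_xG_N(p)>0$, and the remaining identities are the Lagrange multiplier equations on $P'$. (When $\nu=0$, the first one holds because $z=0$.)
\end{proof}

\subsection{Counting chains}

Fix $N$ and $p=(x,z,t)$ as in Lemma \ref{tilt}. Consider a sequence of triples $(g,n,k)$ with
\begin{equation}\label{sequence}
g\to\infty,\qquad n/g\to\nu,\qquad k/g\to\alpha.
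\end{equation}
In the ungraded case, we omit $k$ throughout this section, and all dimensions are total dimensions.

\begin{lem}\label{upper}
There is a constant $\mu'>\mu(p)$ such that $\dim S^k(g,n)\le n!\,(\mu')^{-g}e^{o(g)}$ along \eqref{sequence}.
\end{lem}

\begin{proof}
By Proposition \ref{open}, $U$ is finite at some $p'=(x',z',t)$ with $x'>x$ and $z'>z$. Put $\mu'=\mu(p')$. By Lemma \ref{spanning},
\begin{equation*}
\dim S^k(g,n)\le\dim S^k(g,n+2)\le n!\,U(p')\,(x')^{-g}(z')^{-n}t^{-k-1}=n!\,(\mu')^{-g}e^{o(g)}.\qedhere
\end{equation*}
\end{proof}

\begin{lem}\label{lower}
We have $\dim AH^k(\ct_{g,n})\ge n!\,\mu(p)^{-g}e^{o(g)}$ along \eqref{sequence}.
\end{lem}

\begin{proof}
We construct enough chains and apply Proposition \ref{independence}. Most of each chain will consist of blocks counted by $G_N$. A short final segment will then adjust the genus, number of legs, and codimension to their exact values. Throughout, $g$ is sufficiently large.

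Because $G_N(p)=1$, the monomials of $G_N$, evaluated at $p$, define a probability distribution on their finitely many exponent vectors. By Lemma \ref{tilt}, its mean is $\gamma\cdot(1,\nu,\alpha)$, where $\gamma=x\,\partial_xG_N(p)>0$. Choose $\ell=o(g)$ with
\begin{equation*}
g^{2/3}+|n-\nu g|+|k-\alpha g|=o(\ell),
\end{equation*}
and put $r=\lfloor(g-\ell)/\gamma\rfloor$. By Chebyshev's inequality, a sum of $r$ independent samples lies within distance $g^{2/3}$ of its mean with probability at least $1/2$. There are $O(g^2)$ lattice points within this distance. One of them,
\begin{equation*}
(g',n',k')=(g-\ell)(1,\nu,\alpha)+O(g^{2/3}),
\end{equation*}
therefore has probability at least $g^{-3}$. If $\nu=0$, then $z=0$, so $n'=0$. Let $c$ be the coefficient of $x^{g'}z^{n'}t^{k'}$ in the polynomial $G_N^r$. We have shown that
\begin{equation}\label{coefficient}
c\ge g^{-3}x^{-g'}z^{-n'}t^{-k'}=\mu(p)^{-g}e^{o(g)}.
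\end{equation}
On any given set of $n'$ labels, there are $n'!\,c$ sequences of $r$ blocks which have total genus $g'$ and codimension $k'$, and whose white vertices carry elements of $\cB_2$ of size at most $N$.

It remains to account for
\begin{equation*}
(g'',n'',k'')=(g,n,k)-(g',n',k')=\ell\,(1,\nu,\alpha)+o(\ell).
\end{equation*}
Note that $n''\ge0$, whether or not $\nu$ vanishes. Fix an integer $j\ge1$ such that $(h+1)\nu/j$ is less than $1$, and, in the graded case, also less than $\alpha$ and $2+\nu-\alpha$. Put $m=\lfloor n''/j\rfloor$. We complete each sequence of $r$ blocks to a chain as follows.
\begin{itemize}
\item At the beginning, place the vertex $w_0$ of genus 1, with its fundamental class.
\item After the $r$ blocks, place $m$ blocks whose white vertices have genus 0 and $j$ labels each.
\item End with a black vertex, followed by a white vertex of genus $g''-1-(m+1)h$ carrying the remaining $n''-mj<j$ labels.
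\end{itemize}
By the choice of $j$, the genus of the last vertex tends to infinity. We thus obtain a chain of genus $g$ with $n$ legs.

On each of the last $m+1$ white vertices, place a non-zero power of a $\psi$ class. By Lemma \ref{range}, the codimension added to $k'$ in this way, including the new edges and copies of $\beta$, can be made equal to any integer between
\begin{equation*}
(m+1)(h+1)\qquad\text{and}\qquad2g''+n''-3-(m+1)h.
\end{equation*}
In the graded case, the choice of $j$ ensures that $k''$ lies in this interval, and we fix exponents achieving it. In the ungraded case, we take all exponents to be 0.

Distributing the $n$ labels in all possible ways, we obtain
\begin{equation*}
\frac{n!}{n'!\,(j!)^m\,(n''-mj)!}\cdot n'!\,c\ \ge\ \frac{n!\,c}{(j!)^{m+1}}
\end{equation*}
classes in $AH^k(\ct_{g,n})$. For each underlying chain $A$, the classes supported on $A$ are the images under $\Phi_A$ of linearly independent pure tensors. By Proposition \ref{independence}, all of these classes are linearly independent. As $m=o(g)$, the lemma now follows from \eqref{coefficient}.
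\end{proof}

\begin{proof}[Proof of Theorem \ref{enlargement_thm}]
Suppose that the theorem fails for some $\cF$ and $\eps$. Then, for each $i\ge2$, there are $g\ge i$ and $n\le g/\eps$ with
\begin{equation*}
\dim S(g,n)>(1-1/i)^g\dim AH^{*}(\ct_{g,n}).
\end{equation*}
After passing to a subsequence, $n/g$ converges to some $\nu\ge0$. The ungraded case of Lemmas \ref{upper} and \ref{lower} gives
\begin{equation*}
\dim S(g,n)\le\big(\mu(p)/\mu'\big)^ge^{o(g)}\dim AH^{*}(\ct_{g,n}).
\end{equation*}
As $\mu(p)/\mu'<1$ does not depend on $i$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
Part (i) is Theorem \ref{enlargement_thm} with $\cF=\emptyset$.

If part (ii) failed, we would obtain in the same way a sequence of triples $(g,n,k)$, with $g\to\infty$, along which
\begin{equation*}
\left(\frac{\dim RH^k(\ct_{g,n})}{\dim AH^k(\ct_{g,n})}\right)^{1/g}\to1.
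\end{equation*}
On a subsequence, $n/g\to\nu$ and $k/g\to\alpha$, where $\eps\le\alpha\le2+\nu-\eps$. This contradicts the graded case of Lemmas \ref{upper} and \ref{lower}.
\end{proof}

\end{document}
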